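\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{MT}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
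\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\mt}{\widetilde{\mathfrak{m}}}
\newcommand{\st}{\widetilde{\mathfrak{s}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\St}{\widetilde{S}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title{Linear preservers as group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p\ge5$, we show that a Lie algebra of matrices normalized by an irreducible group is, up to a torus, the Lie algebra of a reductive group. There is no condition relating $p$ to the size of the matrices. We use this to classify, up to a diagonalizable quotient, the connected subgroup schemes of $\GL(V)$ containing a semisimple group for which $V$ is restricted and irreducible, and to solve the corresponding linear preserver problems as group schemes.
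\end{abstract}

\maketitle

Frobenius \cite{Fr} showed in 1897 that the linear maps on square matrices which fix the determinant are $X\mapsto AXB$ and $X\mapsto AX^tB$ with $\det(AB)=1$. Ninety years later, Waterhouse \cite{Wa} found the corresponding statement over every commutative ring, by computing the preserver of the determinant as a group scheme. This is the strong form of a \emph{linear preserver problem} (LPP): given a polynomial $f$ on a vector space $V$, or a subvariety $Z$ of $\P(V)$, find the subgroup scheme of $\GL(V)$ that stabilizes it. Bermudez, Garibaldi, and Larsen \cite{BGL} treated the case where $Z$ is the closed orbit of a semisimple group $G$, and from it deduced the answer for two families of representations with a 1-dimensional ring of invariants.

There is a general method for finding the points of the preserver over an algebraically closed field. If $f$ is invariant under an irreducible semisimple group $G$, one consults the list of smooth connected overgroups of $G$, due to Dynkin \cite{Dy} in characteristic zero and to Seitz \cite{Se} and Testerman \cite{Te} in characteristic $p$. This approach of \cite{PD} and \cite{Gu} was carried furthest by Garibaldi and Guralnick \cite{GG}, who showed that the reduced identity component of the preserver is usually $G$. In characteristic $p$ it does not determine the group scheme, and smoothness has had to be checked in particular cases or for large $p$. What is missing is a list of the non-reduced overgroups, whose Lie algebras could a priori be of Cartan type, for example. We supply that list. For a connected semisimple subgroup $M$ of $\GL(V)$, write $M\{r\}$ for the image in $\GL(V)$ of the $r$-th Frobenius kernel of its simply connected cover.

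\begin{MT}
Let $V$ be a finite-dimensional vector space over an algebraically closed field of characteristic $p\ge5$.
\begin{enumerate}
\item If a Lie subalgebra $\h\subseteq\gl(V)$ is normalized by an irreducible subgroup $\Gamma$ of $\GL(V)$, then there is a connected reductive subgroup $R$, normalized by $\Gamma$, such that $[\Lie R,\Lie R]\subseteq\h\subseteq\Lie R$.
\item Let $G\subseteq\GL(V)$ be connected semisimple, with $V$ irreducible of restricted highest weight. For every connected closed subgroup scheme $H\supseteq G$, there is a chain of connected semisimple groups $M_1\supseteq\cdots\supseteq M_s\supseteq G$ such that the derived subgroup of $H$ is
\[
M_1\{1\}\cdot M_2\{2\}\cdots M_{s-1}\{s-1\}\cdot M_s,
\]
and the quotient of $H$ by it is diagonalizable.
\end{enumerate}
\end{MT}

These are Theorems \ref{lie} and \ref{schemes}. In (1), $\Gamma$ may be finite. The chains in (2) can be read off from the tables of Seitz and Testerman. In sections \ref{LPP.sec} and \ref{smooth.sec} we draw three conclusions about LPPs. For pairs $(G,V)$ with no unusual overgroups, the preserver of \emph{every} $G$-stable subvariety other than $\emptyset$, $\P(V)$, and an invariant quadric is smooth and normalizes $G$ (Theorem \ref{varieties}). For the same pairs, there is a closed formula for the preserver of every invariant polynomial (Theorem \ref{polys}). For all pairs, the preserver of an invariant of degree $d$ is smooth once $p$ exceeds a bound that depends on $d$ and the highest weight but not on $\dim V$ (Theorem \ref{smooth}).

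Earlier results that integrate Lie algebras in characteristic $p$, such as those of Nori \cite{No}, Serre \cite{Serre}, and Balaji--Deligne--Parameswaran \cite{BDP}, assume that $p$ is large compared with the dimension or the height of the representation. The smoothness theorems of \cite{HS} and \cite{MST} also use bounds that grow with the dimension. Our method is to replace such bounds by irreducibility, which forbids any canonically defined non-commutative solvable subalgebra. We then invoke Premet's proof of Kostrikin's conjecture on sandwich elements. Sandwich elements and canonical parabolic subgroups are used in a related way by Premet and Stewart \cite{PS} to study subalgebras of the exceptional Lie algebras. The form of (2) is modeled on the classification of non-reduced parabolic subgroups by Wenzel \cite{We} and Haboush--Lauritzen \cite{HL}.

Part (1) is false in characteristics 2 and 3 (Example \ref{sharp}), and we do not offer a substitute there. It applies to all irreducible representations, but we prove (2) only for restricted ones.

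\subsection*{Applications of the scheme-theoretic solution}
Knowing the group scheme is what allows one to leave algebraically closed fields. Smoothness is the condition needed to classify the twisted forms of $f$ by Galois cohomology. A computation that holds in every characteristic gives the preserver over rings. For instance, a single octic has preserver $E_8\times\mu_8$ over every $\Z[1/6]$-algebra (Corollary \ref{E8}).

\subsection*{Notation}
Until section \ref{rings.sec}, $K$ is an algebraically closed field of characteristic $p\ge5$ and $V\ne0$ is a finite-dimensional $K$-vector space. Subgroup schemes are closed, and reductive and semisimple groups are smooth and connected. For a group scheme $H$ we write $H^\circ$ for the identity component, $\D(H)$ for the derived subgroup, and $H[r]$ for the kernel of the $r$-th Frobenius map. We write $\Gm\subseteq\GL(V)$ for the scalars. If $M$ is semisimple, $\Mt$ is its simply connected cover and $\mt=\Lie\Mt$. Our general references are \cite{DG} and \cite{Jan}.

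\section{Irreducible groups and solvable subalgebras}\label{solv.sec}

Let $\Gamma$ be any group of linear transformations acting irreducibly on $V$. A subspace of $\End(V)$ is \emph{$\Gamma$-stable} if it is stable under conjugation by $\Gamma$.

\begin{eg}
If $H\subseteq\GL(V)$ is a subgroup scheme with $\Gamma\subseteq H(K)$, then $\Lie H$ is $\Gamma$-stable. So the results of sections \ref{solv.sec}--\ref{lie.sec} apply to the preserver of any tensor whose ordinary symmetry group is irreducible.
\end{eg}

We will use Clifford's theorem in the following form.

\begin{lem}\label{clifford}
Let $A\subseteq\End(V)$ be a $\Gamma$-stable associative subalgebra with $1$. Then $V=\bigoplus_jU_j\ot W_j$ with $A=\prod_j\End(U_j)$. The elements of $\Gamma$ that stabilize $U_j\ot W_j$ act on it by transformations $a\ot b$. The $a$ that occur form an irreducible group on $U_j$, and the $b$ form an irreducible group on $W_j$.
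\end{lem}

\begin{proof}
If $J$ is the radical of $A$, then $JV$ is a proper $\Gamma$-stable subspace, so $J=0$. This gives the decomposition. The group $\Gamma$ permutes the summands, so the stabilizer of each summand acts irreducibly on it. The stabilizer normalizes $\End(U_j)\ot1$, hence acts by transformations $a\ot b$. A subspace stable under all the $a$, or all the $b$, gives a stable subspace of $U_j\ot W_j$.
\end{proof}

\begin{prop}\label{solv}
Every $\Gamma$-stable solvable Lie subalgebra of $\gl(V)$ is commutative and consists of diagonalizable transformations.
\end{prop}

\begin{proof}
A commutative $\Gamma$-stable subalgebra generates a commutative associative algebra, which is semisimple by Lemma \ref{clifford}. So it suffices to prove commutativity. If that fails, let $\n$ be the last non-commutative term of the derived series. For $z\in[\n,\n]$, the map $\ad z$ is diagonalizable and $(\ad z)^2\n=0$. Hence $[\n,\n]$ is central in $\n$.

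Apply Lemma \ref{clifford} to the associative algebra generated by $\n$, and replace $V$ by some $U_j$ on which $\n$ acts non-commutatively. After adding the scalars to $\n$, we may assume that $\n$ is irreducible on $V$ and $[\n,\n]=K\subseteq\n$. For $x\in\n$ we have $(\ad x)^p\n=0$, so $x^p$ is a scalar. As all triple commutators vanish and $p\ge3$, Jacobson's formula gives $(x+y)^p=x^p+y^p$. Therefore
\[
E:=\{x\in\n\mid x^p=0\}
\]
is a $\Gamma$-stable complement to $K$ in $\n$. The commutator is a nondegenerate alternating form on $E$, because an element of its radical is a nilpotent scalar.

Choose a basis $x_1,y_1,\ldots,x_m,y_m$ of $E$, with $m\ge1$, such that $[y_i,x_i]=1$ and the other pairs commute. The associative algebra with these generators and relations, together with $x_i^p=y_i^p=0$, has dimension at most $p^{2m}$. It maps onto the endomorphism algebra of $K[t_1,\ldots,t_m]/(t_1^p,\ldots,t_m^p)$, via $x_i\mapsto t_i$ and $y_i\mapsto\partial/\partial t_i$. So this truncated polynomial ring is its only simple module, and we identify it with $V$.

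Let $\epsilon\in\GL(V)$ be the substitution $t_i\mapsto-t_i$. It anticommutes with $E$, and by Schur's lemma this property determines $\epsilon$ up to a scalar. Thus $\gamma\epsilon\gamma^{-1}$ is a multiple of $\epsilon$ for each $\gamma\in\Gamma$. But $\tr\epsilon=1$ because $p$ is odd, so $\gamma\epsilon\gamma^{-1}=\epsilon$. Since $\epsilon$ is not a scalar, this contradicts the irreducibility of $\Gamma$.
\end{proof}

\section{Modules for classical Lie algebras}\label{mod.sec}

The following facts about a semisimple group $M$ are standard for $p\ge5$.

\begin{enumerate}
\item[(C1)] The Lie algebra of each simple factor of $\Mt$ is perfect, and is simple modulo its center. The simple algebras so obtained are called \emph{classical}. The center is zero except in type $A_{n-1}$ with $p\mid n$. See \cite{St}.
\item[(C2)] Every central extension of $\mt$ splits, uniquely \cite{vdK}. Thus $\mt$ is the universal central extension of its quotient by its center.
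\item[(C3)] Every isomorphism between Lie algebras of simply connected semisimple groups is the differential of a unique isomorphism of groups. The derivation algebra of $\mt$ modulo its center is the Lie algebra of the adjoint group. See \cite{St}, \cite{Bl}, and \cite{Sel}.
\item[(C4)] A simple $\Mt$-module is simple for $\mt$ if and only if its highest weight is restricted, and each restricted simple $\mt$-module arises from exactly one such module \cite[II.3]{Jan}.
\end{enumerate}

By (C4), a semisimple restricted $\mt$-module has a unique action of $\Mt$ making it a sum of simple modules with restricted highest weights. We call this the \emph{canonical action}. All $\mt$-homomorphisms between such modules are $\Mt$-homomorphisms. By (C1), if $R$ is reductive with derived group $M$, then $[\Lie R,\Lie R]$ is the image of $\mt$. The quotient of $\Lie R$ by it is spanned by the Lie algebra of a maximal torus.

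Most simple $\mt$-modules are not restricted and so carry no action of $\Mt$. The goal of this section is to rule those out.

\begin{prop}\label{restr}
Let $\rho\colon\mt\to\gl(V)$ be a homomorphism of Lie algebras whose image is stable under an irreducible group $\Gamma$. Then $V$ is a semisimple restricted $\mt$-module.
\end{prop}

\begin{proof}
By Lemma \ref{clifford}, $V$ is semisimple and we may assume that it is simple. Discarding the factors of $\mt$ that act trivially, we may assume that $\ker\rho$ is central. There is a linear form $\chi$ on $\mt$ such that $\rho(x)^p-\rho(x^{[p]})=\chi(x)^p$ for all $x$. Suppose that $\chi\ne0$.

Let $N$ be the normalizer of $\rho(\mt)$ in $\GL(V)$, with its reduced structure. It is irreducible on $V$. By (C2) and (C3), it acts on $\mt$ through a homomorphism $N\to\Aut(\Mt)$, compatibly with $\rho$. This action fixes $\chi$, and its kernel on points consists of the scalars. Write $M_{\ad}$ for the adjoint group, and $e_\alpha,h_\alpha$ for the elements of a Chevalley basis of $\mt$.

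\emph{The orbit of $\chi$ under $M_{\ad}$ is closed.} Otherwise, Kempf's theorem \cite[Th.~3.4]{Ke} attaches to $\chi$ a proper parabolic subgroup. If we use a length function invariant under $\Aut(\Mt)$, this parabolic is normalized by every automorphism fixing $\chi$. The Lie algebra $\mathfrak u$ of its unipotent radical then has solvable and $N$-stable image under $\rho$. By Proposition \ref{solv}, $\rho(e_\alpha)$ is diagonalizable for a root vector $e_\alpha\in\mathfrak u$. As $\ad e_\alpha$ is nilpotent, $\rho(e_\alpha)$ is central in $\rho(\mt)$, which is false.

\emph{Some maximal torus $T$ of $M_{\ad}$ fixes $\chi$.} We recall the argument from \cite{KW}. The linear forms vanishing on all positive root vectors make up a subspace $Y$ stable under a Borel subgroup, so $M_{\ad}\cdot Y$ is closed. Take $\chi_0$ that vanishes on all $e_\alpha$ and on no $h_\alpha$. Then $\mt\cdot\chi_0+Y=\mt^*$, so $M_{\ad}\cdot Y$ is also dense. Thus $\chi$ is conjugate to an element of $Y$. The limit of that element under a regular dominant cocharacter is fixed by a maximal torus, and it lies in the orbit of $\chi$ because the orbit is closed.

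From now on take roots with respect to $T$, so that $\chi(e_\alpha)=0$ for all $\alpha$. The connected group $T$ permutes the finitely many simple modules with $p$-character $\chi$, so it fixes each of them. Hence $T$ lies in the image of $N$, and its preimage $T'$ is a maximal torus of $N$. We view the roots of $\mt$ as characters of $T'$.

By Clifford's theorem, $V$ is a sum of simple $N^\circ$-modules that are conjugate under $N$, and $N^\circ$ is reductive. Choose a Euclidean norm on the real character space of $T'$ that is invariant under the normalizer of $T'$ in $N$. Then there is a number $c$ such that every simple $N^\circ$-submodule has highest weight of norm $c$. Consequently, all weights of $V$ have norm at most $c$.

Order the roots by a generic linear function on this character space, and let $\mu$ be the weight of $V$ at which the function is largest. Take a common eigenvector $u\ne0$ for the $h_\alpha$ in the $\mu$-weight space. It is killed by $e_\alpha$ for $\alpha>0$, and it generates $V$. So every weight of $V$ is obtained from $\mu$ by subtracting simple roots of $\mt$.

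Since $\chi\ne0$, there is a simple root $\alpha$ with $\chi(h_\alpha)\ne0$. If $h_\alpha u=au$, then $a^p-a=\chi(h_\alpha)^p\ne0$, so $a\notin\mathbb F_p$. The identity
\[
e_\alpha e_{-\alpha}^ju=j(a-j+1)e_{-\alpha}^{j-1}u
\]
shows that $\mu-\alpha$ and $\mu-2\alpha$ are weights of $V$. By strict convexity of the norm,
\begin{equation}\label{short}
\|\mu-\alpha\|<c.
\end{equation}

Each root subgroup of $N^\circ$ maps onto a root subgroup $U_\beta$ of $M_{\ad}$, and its root is a positive rational multiple of $\beta$. Here $\beta\ne\alpha$. Indeed, $U_\alpha$ moves $e_{-\alpha}$ to $e_{-\alpha}+th_\alpha-t^2e_\alpha$ and so does not fix $\chi$. If $\beta\ne\alpha$ is positive, then adding a positive multiple of $\beta$ to $\mu-\alpha$ never gives a weight of $V$. So $e_{-\alpha}u$ is fixed by all positive root subgroups of $N^\circ$. Because $V$ is semisimple for $N^\circ$, its weight $\mu-\alpha$ is the highest weight of a simple submodule. This contradicts \eqref{short}.
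\end{proof}

\section{Lie algebras normalized by an irreducible group}\label{lie.sec}

\begin{thm}\label{lie}
Let $\h\subseteq\gl(V)$ be a Lie subalgebra that is stable under an irreducible group $\Gamma$. There is a reductive subgroup $R\subseteq\GL(V)$, normalized by $\Gamma$ and containing $\Gm$, such that
\[
[\h,\h]=[\Lie R,\Lie R]\quad\text{and}\quad\h\subseteq\Lie R.
\]
If $\h$ acts irreducibly on $V$, then $R=\D(R)\cdot\Gm$, and $R$ contains every connected subgroup scheme that normalizes $[\h,\h]$.
\end{thm}

An element $c$ of a Lie algebra is a \emph{sandwich} if $(\ad c)^2=0$. The deep result that we use is Kostrikin's conjecture, proved by Premet \cite{P1}, \cite{P2}: \emph{a finite-dimensional simple Lie algebra over an algebraically closed field of characteristic at least $5$ with no nonzero sandwich is classical.} It also follows from the classification of simple Lie algebras surveyed in \cite{PStr}.

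\begin{proof}[Proof of Theorem \ref{lie}]
Let $\mathfrak z$ be the center of $\h$ and put $L=\h/\mathfrak z$. We claim that
\begin{equation}\label{star}
\parbox{4.2in}{a $\Gamma$-stable solvable subalgebra of $L$ is commutative and contains no nonzero element whose adjoint action on $L$ is nilpotent.}
\end{equation}
Indeed, its preimage in $\h$ is commutative and diagonalizable by Proposition \ref{solv}. An element whose adjoint action on $\h$ is both diagonalizable and nilpotent lies in $\mathfrak z$.

\smallskip
\emph{The socle of $L$.} By \eqref{star}, the radical of $L$ is zero. So the sum $\Sigma$ of the minimal ideals of $L$ is a direct sum of perfect ideals. The radical of $\Sigma$ is commutative by \eqref{star}, so its elements satisfy $(\ad x)^3L=0$, and it too is zero. Let $I$ be a minimal ideal of $L$ and $J$ a minimal ideal of $I$. Then $J$ is an ideal of $\Sigma$, hence is non-commutative, hence is perfect. Thus $[L,J]\subseteq[I,J]\subseteq J$ and $J=I$. That is, $\Sigma$ is a direct sum of simple algebras.

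Let $c,c'$ be sandwiches of $\Sigma$, let $x\in\Sigma$, and write $C,C',X$ for their adjoint actions on $\Sigma$. From
\[
0=\ad[c,[c,x]]=C^2X-2CXC+XC^2
\]
we get $CXC=0$, and likewise $C'XC'=0$. Expanding the square gives $[C,C']^2=0$. So the set of sandwiches is closed under the bracket. By Jacobson's theorem on weakly closed sets \cite[II.2]{Jac}, its span is a nilpotent subalgebra. This subalgebra is $\Gamma$-stable and $(\ad c)^3L=0$, so $c=0$ by \eqref{star}. By Premet's theorem, each simple summand of $\Sigma$ is classical.

The centralizer of $\Sigma$ in $L$ is an ideal that meets $\Sigma$ trivially, so $L$ embeds in $\Der\Sigma$. By (C3), $L/\Sigma$ is commutative. Let $\s$ be the derived algebra of the preimage of $\Sigma$ in $\h$. It is a $\Gamma$-stable ideal of $\h$ and a perfect central extension of $\Sigma$, and $\h/\s$ is solvable.

\smallskip
\emph{The semisimple part of $R$.} By (C2), $\s$ is the image of a homomorphism $\mt\to\gl(V)$ with central kernel, for some simply connected semisimple group $\Mt$. By Proposition \ref{restr}, $V$ has a canonical action of $\Mt$. Let $M$ be the image of $\Mt$. It has the same dimension as $\Mt$, and $[\Lie M,\Lie M]=\s$. Each element of $\Gamma$ induces an automorphism of $\Mt$ by (C2) and (C3), so it normalizes $M$ by the uniqueness of the canonical action.

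Write $V=\bigoplus_jU_j\ot W_j$ as in Lemma \ref{clifford}, for the associative algebra generated by $\s$. Then $M$ acts on the $U_j$ and commutes with $C:=\prod_j\GL(W_j)$. Let $\mathcal N$ be the scheme-theoretic normalizer of $\s$ in $\GL(V)$. Because $\s$ is perfect, the kernel of $\Lie\mathcal N\to\Der\Sigma$ is the centralizer of $\s$, which is $\Lie C$. By (C3),
\[
\dim\Lie\mathcal N\le\dim M+\dim C=\dim(M\cdot C).
\]
As $\mathcal N$ contains $M\cdot C$, it is smooth and $\mathcal N^\circ=M\cdot C$.

\smallskip
\emph{The center of $R$.} We have $\h\subseteq\Lie\mathcal N$. Each $x\in\Lie\mathcal N$ acts on $U_j\ot W_j$ as $a_j\ot1+1\ot b_j$, with $b_j$ determined up to adding a scalar. Let $\mathfrak b_j\subseteq\gl(W_j)$ consist of all the $b_j$ arising from elements of $\h$. It is a Lie algebra, and $\mathfrak b_j/K$ is a quotient of $\h/\s$. So $\mathfrak b_j$ is solvable. By Lemma \ref{clifford} and Proposition \ref{solv}, it is commutative and diagonalizable. Let $D_j\subseteq\GL(W_j)$ be the torus of transformations that are scalar on each weight space of $\mathfrak b_j$. Put $D=\prod_jD_j$ and $R=M\cdot D$. This is a reductive group normalized by $\Gamma$.

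Consider the space of $x\in\Lie\mathcal N$ such that $b_j\in\Lie D_j$ for all $j$. It contains $\h$ and $\Lie R$, and it meets $\Lie C$ in $\Lie D$. Its dimension is therefore at most $\dim M+\dim D=\dim R$, so it equals $\Lie R$. Hence $\h\subseteq\Lie R$, and $\s\subseteq[\h,\h]\subseteq[\Lie R,\Lie R]=\s$.

Finally, suppose $\h$ is irreducible. Then $R$ is irreducible, so its central torus $D$ is $\Gm$. There is thus only one index $j$, and $R\subseteq\GL(U_j)\ot1$, which forces $\dim W_j=1$. So $C=\Gm$ and $\mathcal N^\circ=R$.
\end{proof}

\begin{eg}[characteristics 2 and 3]\label{sharp}
Take $G$ of type $G_2$ in characteristic 3 or of type $F_4$ in characteristic 2. Its Lie algebra is perfect, and the short root vectors generate a proper ideal $\h$, which is a simple Lie algebra. Embed $G$ in $\GL(V)$ for $V=\h$. Then $\h$ is $G$-stable and irreducible. If there were a group $R$ as in the theorem, the connected group $G$ would act on $R$ by inner automorphisms, so $G\subseteq R$. Then $\Lie G=[\Lie G,\Lie G]$ would be contained in $\h$, which is false.
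\end{eg}

\section{Subgroup schemes containing a semisimple group}\label{schemes.sec}

From here on, $G\subseteq\GL(V)$ is a semisimple group acting irreducibly on $V$, with highest weight $\la$. We say that $V$ is \emph{restricted} if $\la$ is a restricted weight of $\Gt$. By (C4), this means that $[\Lie G,\Lie G]$ is irreducible on $V$. In that case $V$ is also restricted for every semisimple group containing $G$.

Given semisimple subgroups $M_1\supseteq\cdots\supseteq M_s\supseteq G$ of $\GL(V)$, put
\begin{equation}\label{chain}
E=M_1\{1\}\cdot M_2\{2\}\cdots M_{s-1}\{s-1\}\cdot M_s.
\end{equation}
Each factor is normalized by those to its right, so $E$ is a connected subgroup scheme containing $G$. It is perfect. To see this, note that a homomorphism from $\Mt[r]$ to a commutative group scheme is trivial on $\Mt[1]$, because $\mt$ is perfect, and so is trivial by induction on $r$.

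\begin{thm}\label{schemes}
Suppose $V$ is restricted. If $H\subseteq\GL(V)$ is a connected subgroup scheme containing $G$, then $\D(H)$ has the form \eqref{chain} and $H/\D(H)$ is diagonalizable.
\end{thm}

We prove this after the following lemma, which says that an inclusion of Lie algebras between two overgroups of $G$ comes from an inclusion of groups.

\begin{lem}\label{nest}
Suppose $V$ is restricted, and let $S$ and $M$ be semisimple subgroups of $\GL(V)$ containing $G$. If $[\Lie S,\Lie S]\subseteq\Lie(M\cdot\Gm)$, then $S\subseteq M$.
\end{lem}

\begin{proof}
The algebra $[\Lie S,\Lie S]$ is perfect, so it lies in the image of $\mt$. By (C2), the inclusion lifts uniquely to a homomorphism $\iota\colon\st\to\mt$, which commutes with the action of $G$. It suffices to show that $\iota$ is the differential of a homomorphism $\St\to\Mt$. For then the resulting action of $\St$ on $V$ agrees with the given one by (C4).

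We do this for one simple factor $Y$ of $\Mt$ at a time. Let $\iota_Y\colon\st\to\Lie Y$ be the corresponding component of $\iota$, and let $V_Y$ be the corresponding tensor factor of $V$. Let $X$ be the image of $\Gt$ in $Y$. It normalizes $\mathfrak a:=\iota_Y(\st)$ and is irreducible on $V_Y$. In particular, $X$ lies in no proper parabolic subgroup of $Y$.

Suppose $Y=\SL(W)$. Then $X$ is irreducible on $W$. By Proposition \ref{restr}, $W$ has a canonical action of $\St$, which is what we want.

Suppose $Y$ has type $B$, $C$, or $D$, with natural module $W$. The $\st$-module $V_Y$ is restricted by Proposition \ref{restr}, and $\Lie Y$ acts faithfully on $V_Y$. So $\iota_Y$ respects the $p$-th power maps, and $W$ is a restricted $\st$-module. Let $W_0$ be its socle. The subspace $W_0\cap W_0^\perp$ is totally isotropic and $X$-stable, hence zero. Then $W_0^\perp$ is a submodule meeting the socle trivially, so $W=W_0$. The bilinear form on $W$ is an $\st$-homomorphism $W\to W^*$, so it is invariant under the canonical action of $\St$. We obtain a homomorphism from $\St$ to $\SO(W)$ or $\Sp(W)$, and it lifts to $Y$.

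Suppose $Y$ is of exceptional type. Then $\Lie Y$ is simple. Also $\mathfrak a$ is irreducible on $V_Y$, so it has trivial center and is a direct sum of classical simple algebras. If $X\ne Y$, the Main Theorem of \cite{Te} says that $(Y,X)$ appears in Table \ref{exc}, and that $\dim V_Y=7$ when $Y=G_2$. The last column of the table can be found in \cite[Table 10.1]{LS}. In every case $\Lie X$ is simple, and the image of $\Lie\Gt$ is a nonzero ideal in it. Hence $\Lie X\subseteq\mathfrak a\subseteq\Lie Y$.

\begin{table}[ht]
\[
\begin{array}{|ccc|l|}\hline
Y&X&p&\text{composition factors of $\Lie Y/\Lie X$}\\ \hline
G_2&A_1&\ge11&11\\
G_2&A_1&7&8,\ 3\\
F_4&G_2&7&38\\
E_6&A_2&\ge7&35,\ 35\ \text{(dual, not isomorphic)}\\
E_6&G_2&\ne7&64\\
E_6&C_4&\ge5&42\\
E_6&F_4&\ge5&26\\ \hline
\end{array}
\]
\caption{Proper connected subgroups $X$ of exceptional groups $Y$ that are irreducible on a nontrivial restricted $Y$-module, for $p\ge5$. Composition factors are listed by dimension.}\label{exc}
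\end{table}

We claim that $\mathfrak a$ equals $\Lie X$ or $\Lie Y$. Only the second and fourth lines of the table need comment. On the fourth line, an intermediate $X$-submodule is not self-dual, whereas a direct sum of classical simple algebras is self-dual under any connected group of automorphisms. On the second line, an intermediate $\mathfrak a$ would have dimension 6 or 11. It would then have at least two simple summands, so it could not act faithfully and irreducibly on a space of prime dimension 7. This proves the claim. Thus $\iota_Y$ is the projection onto one factor of $\st$, followed by an isomorphism with $\Lie X$ or $\Lie Y$. By (C3), it comes from a homomorphism $\St\to Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schemes}]
Let $F\colon\GL(V)\to\GL(V)^{(p)}$ be the relative Frobenius map. For a subgroup scheme $X$, define $X'\subseteq X$ by $(X')^{(p)}=F(X)$. Then $X'=X$ when $X$ is smooth, and $M\{r\}'=M\{r-1\}$. Repeating this operation on $H$ eventually gives a smooth group, and we argue by induction on the number of steps required. If $H$ is smooth, then it is reductive because it is irreducible, and we take $s=1$.

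In general, apply Theorem \ref{lie} to $\Lie H$, with $\Gamma=G(K)$. We obtain $R=M_1\cdot\Gm$ containing $H$, with $M_1$ semisimple. In particular $G\subseteq M_1$. Subgroup schemes of height one correspond to restricted Lie subalgebras, so $M_1\{1\}\subseteq H$.

The group $H'$ contains $G$. By induction, there is a chain $M_2\supseteq\cdots\supseteq M_s\supseteq G$ such that
\[
\D(H')=M_2\{1\}\cdots M_{s-1}\{s-2\}\cdot M_s,
\]
and $H'/\D(H')$ is diagonalizable. We have $[\Lie M_2,\Lie M_2]\subseteq\Lie H'\subseteq\Lie R$, so $M_2\subseteq M_1$ by Lemma \ref{nest}. Define $E$ by \eqref{chain}. Then $E\subseteq R$ and $F(E)=\D(F(H))=F(\D(H))$.

Use a bar for images in $\bar R=R/M_1\{1\}$. The kernel $A$ of the map $\bar R\to R^{(p)}$ has height one and Lie algebra $\Lie R/[\Lie R,\Lie R]$. So $A$ is diagonalizable. Being normal in a connected group, it is central. The equality $F(E)=F(\D(H))$ says that $\bar E\cdot A=\D(\bar H)\cdot A$. Taking derived subgroups, and recalling that $E$ is perfect, we find
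\[
\bar E=\D(\D(\bar H)).
\]
Since $E$ and $H$ both contain $M_1\{1\}$, it follows that $E$ is a normal subgroup of $H$.

The quotient $H/E$ is an extension of the diagonalizable group $F(H)/F(E)$ by a subquotient of $A$. It is therefore linearly reductive. It is also connected, so it is diagonalizable by Nagata's theorem \cite[IV.3.3.6]{DG}. As $E$ is perfect, $E=\D(H)$.
\end{proof}

\section{Transformations that preserve a variety or a polynomial}\label{LPP.sec}

All stabilizers below are subgroup schemes of $\GL(V)$. Recall from \cite[\S2]{BGL} that the normalizer of $G$ is smooth, with identity component $G\cdot\Gm$. Its component group consists of the symmetries of the Dynkin diagram that fix $\la$.

\begin{defn}
The pair $(G,V)$ is \emph{ordinary} if $V$ is restricted and every semisimple subgroup of $\GL(V)$ properly containing $G$ is one of $\SL(V)$, $\Sp(V)$, $\SO(V)$.
\end{defn}

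If $G$ is simple and $V$ is restricted, then $(G,V)$ is ordinary unless it occurs in the tables of \cite{Se} and \cite{Te}, as supplemented in \cite{CT}. When $G$ preserves a nonzero quadratic form on $V$, that form is nondegenerate and unique up to a scalar. We denote it by $q$.

Our first result is in the style of Dieudonn\'e's version of the LPP. Compare \cite[\S3]{BGL} for the case where $Z$ is the closed orbit.

\begin{thm}\label{varieties}
Suppose $(G,V)$ is ordinary. Let $Z\subseteq\P(V)$ be a reduced, $G$-stable, closed subscheme other than $\emptyset$, $\P(V)$, and the quadric $q=0$. Then $\Stab(Z)$ is smooth, has identity component $G\cdot\Gm$, and normalizes $G$.
\end{thm}

\begin{proof}
Apply Theorem \ref{lie} to $\h=\Lie\Stab(Z)$. We get a semisimple group $M\supseteq G$ with $\Stab(Z)^\circ\subseteq M\cdot\Gm$ and $[\Lie M,\Lie M]\subseteq\h$. It suffices to show that $M=G$, because $\Stab(Z)$ contains $G\cdot\Gm$ and normalizes its own identity component.

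Let $v\ne0$ be a smooth point of the cone over $Z$. The tangent space there contains $\h v$. If $M$ is $\SL(V)$ or $\Sp(V)$, then $\h v=V$, so $Z=\P(V)$. If $M=\SO(V)$, then $\h v\supseteq Kv+v^\perp$. If $q(v)\ne0$ for some such $v$, this again gives $Z=\P(V)$. Otherwise $Z$ is contained in the irreducible quadric $q=0$ and has the same dimension, so equals it. All of these possibilities were excluded.
\end{proof}

Now let $f$ be a nonconstant homogeneous $G$-invariant polynomial. Its irreducible factors are also invariant. Let $r$ be the smallest $p$-adic valuation of the multiplicity of an irreducible factor of $f$. Let $s\ge r$ be the smallest such valuation among the factors not proportional to $q$, with $s=\infty$ if there are none. Write $\GO(V)^\circ=\SO(V)\cdot\Gm$, and interpret $\GO(V)^\circ[\infty]$ as $\GO(V)^\circ$. For the next result, compare \cite{GG}, where the reduced identity component is determined.

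\begin{thm}\label{polys}
If $(G,V)$ is ordinary, then the stabilizer of the line $Kf$ has identity component
\[
\GL(V)[r]\cdot\GO(V)^\circ[s]\cdot G\cdot\Gm,
\]
where the second factor is omitted if $G$ preserves no nonzero quadratic form. If $s=0$, then $\Stab(f)$ normalizes $G$ and meets $G\cdot\Gm$ in $G\cdot\mu_{\deg f}$.
\end{thm}

\begin{proof}
We use two observations. First, suppose $f_1$ is an irreducible factor of $f$ whose multiplicity is prime to $p$. If $x\in\gl(V)$ and $xf\in Kf$, the Leibniz rule shows that $f_1$ divides $xf_1$. So
\begin{equation}\label{leibniz}
\Lie\Stab(Kf)\subseteq\Lie\Stab(Kf_1).
\end{equation}
Second, for every form $g$, expanding the $p^j$-th power of $g$ composed with a linear map shows that
\begin{equation}\label{frob}
\Stab(Kg^{p^j})=(F^j)^{-1}\bigl(\Stab(Kg)^{(p^j)}\bigr).
\end{equation}
By \eqref{frob}, it suffices to prove the displayed formula when $r=0$.

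If $s=0$, choose $f_1$ not proportional to $q$. By \eqref{leibniz} and Theorem \ref{varieties}, the Lie algebra of $\Stab(Kf)$ is that of $G\cdot\Gm$. So $\Stab(Kf)$ is smooth with identity component $G\cdot\Gm$, and it normalizes $G$. The assertion about $\Stab(f)$ follows.

If $r=0<s$, then the multiplicity of $q$ in $f$ is prime to $p$ and all the other multiplicities are divisible by $p$. By \eqref{leibniz}, $\Stab(Kf)$ has the same Lie algebra as $\GO(V)^\circ$. Theorem \ref{lie} gives $\Stab(Kf)^\circ\subseteq\GO(V)^\circ$, which settles the case $s=\infty$. Otherwise, write $f=q^ag^{p^s}$, where the case already treated applies to $g$. A point of $\GO(V)^\circ$ preserves $Kf$ if and only if it preserves $Kg^{p^s}$. By \eqref{frob}, $\Stab(Kf)^\circ$ is the intersection of $\GO(V)^\circ$ with $\GL(V)[s]\cdot G\cdot\Gm$, as required.
\end{proof}

Three representations with a 1-dimensional ring of invariants are treated in \cite[\S9]{BGL} only over the complex numbers. They do not occur in the tables of Seitz and Testerman, they are not self-dual, and no nontrivial diagram symmetry fixes their highest weights. Theorem \ref{polys} therefore gives the following.

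\begin{cor}[trivectors and spinors]
Let $V$ be $\wedge^3K^7$, $\wedge^3K^8$, or a $64$-dimensional half-spin module, and let $G$ be the image of $\SL_7$, $\SL_8$, or $\Spin_{14}$ respectively. If $f$ is an irreducible homogeneous invariant, then $\Stab(f)=G\cdot\mu_{\deg f}$ as group schemes. \qed
\end{cor}

\section{Smoothness for invariants of small degree}\label{smooth.sec}

We now drop the assumption that $(G,V)$ is ordinary. Put
\[
m=\max\{\pair{\la,\alpha^\vee}\mid\text{$\alpha$ a root of $G$}\}.
\]
For example, $m=1$ for exterior powers of the natural module of $\SL_n$, for half-spin modules, and for $K^{n_1}\ot\cdots\ot K^{n_k}$ under $\SL_{n_1}\times\cdots\times\SL_{n_k}$.

\begin{thm}\label{smooth}
Let $d\ge1$ and suppose $p>2dm$. Then the stabilizer of every $G$-stable subspace of $S^d(V^*)$ is smooth. In particular, so is the preserver of every $G$-invariant form of degree $d$, and of every $G$-stable closed subscheme of $\P(V)$ defined by forms of degree at most $d$.
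\end{thm}

\begin{proof}
Let $H$ be the stabilizer of a $G$-stable subspace $Y$. As $m<p$, the module $V$ is restricted. Theorem \ref{lie} gives a semisimple group $M\supseteq G$ such that $H^\circ\subseteq M\cdot\Gm$ and $\mt$ stabilizes $Y$. We must show that $M$ stabilizes $Y$.

Write $\Mt=\prod_i\Mt_i$ with simple factors, and $V=\bigotimes_iV_i$ with highest weights $\la_i$. Let $\theta_i$ be the highest root of $\Mt_i$. The map $\Gt\to\Mt_i$ is nontrivial, because $G$ is irreducible on $V_i$. So some coroot of $G$ gives a nonzero cocharacter of $\Mt_i$, whose weights on $V_i$ are at most $m$. Conjugate it to a dominant cocharacter $\eta$. Among the nonzero dominant elements of the coroot lattice, $\theta_i^\vee$ is the smallest in the dominance order. Hence
\[
\pair{\la_i,\theta_i^\vee}\le\pair{\la_i,\eta}\le m.
\]
Every coroot is a sum of at most two coroots of long roots. It follows that $|\pair{\nu,\beta^\vee}|\le2dm<p$ for every root $\beta$ of $M$ and every weight $\nu$ of $S^d(V^*)$.

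The divided powers $e_\beta^{(j)}$ with $j\ge p$ therefore act as zero on $S^d(V^*)$. So the root subgroup of $\beta$ acts by $\sum_{j<p}t^je_\beta^j/j!$, and it stabilizes $Y$. Thus $H^\circ=M\cdot\Gm$ is smooth.

For a subscheme, take $Y$ to be the degree $d$ part of its saturated ideal. For a nonzero form $f$, take $Y=Kf$. Then $\Stab(f)$ is the kernel of a character of $H$, and this character has nonzero differential on $\Gm$ because $d<p$.
\end{proof}

Some hypothesis is needed, even for reduced hypersurfaces.

\begin{eg}[alternating matrices]
Let $n=4p$, let $V$ be the space of alternating $n$-by-$n$ matrices, and let $G$ be the image of $\SO_n$. The form $f(X)=\Pf(X)+\tr(X^2)^p$ is $G$-invariant. It has the same partial derivatives as the Pfaffian. These have no common factor, so $f$ is square-free. Moreover $f$ is killed by $\mathfrak{sl}_n$. If the stabilizer of the hypersurface $f=0$ were smooth, it would contain the image of $\SL_n$ by Lemma \ref{nest}. That is not so, because $\tr(X^2)$ is not $\SL_n$-invariant.
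\end{eg}

\section{Other base fields and rings}\label{rings.sec}

Smoothness, and equality of closed subgroup schemes, can be checked over an algebraic closure. So the conclusions of sections \ref{LPP.sec} and \ref{smooth.sec} hold over any field $k$ of characteristic at least 5, for split or non-split $G$, provided their hypotheses hold over $\bar k$. When $\Stab(f)$ is smooth, every torsor under it has a point over the separable closure. A form that is equivalent to $f$ over $\bar k$ is then equivalent to $f$ over a separable extension, and such forms are classified by the Galois cohomology set $H^1(k,\Stab(f))$.

Over a ring, one combines the fibers as in \cite{Wa}. We illustrate this with the split group $G$ of type $E_8$ over $\Z[1/6]$, acting on its Lie algebra $V$. Let $q$ be a primitive invariant quadratic form. The invariants in $S^8(V^*)$ form a direct summand of rank 2, and $q^4$ is primitive in it. Extend $q^4$ to a basis $q^4,f$ of this summand. For the following result, compare \cite{GG} (over a field).

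\begin{cor}[$E_8$]\label{E8}
For every commutative $\Z[1/6]$-algebra $A$, the group of invertible $A$-linear transformations of $V\ot A$ that preserve $f$ is $G(A)\times\mu_8(A)$.
\end{cor}

\begin{proof}
First work over an algebraically closed field of characteristic $p\ge5$. The smallest nontrivial module for $E_8$ has dimension 248. If $M$ is a semisimple group with $G\subsetneq M\subseteq\GL(V)$, then $G$ maps nontrivially to each simple factor of $M$. So $M$ is simple, and is classical with a natural module of dimension at least 248. Hence $(G,V)$ is ordinary.

The form $f$ is not a multiple of $q^4$. If $f=q^ag^p$ with $g$ nonconstant, then $8=2a+p\deg g$. This makes $\deg g$ even and the right side at least 10, which is impossible. So $s=0$ in Theorem \ref{polys}, and $\Stab(f)=G\times\mu_8$. In characteristic zero all group schemes are smooth, and the same description of the overgroups of $G$ gives the same equality.

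Thus the closed immersion $G\times\mu_8\to\Stab(f)$ over $\Z[1/6]$ is an isomorphism on each fiber. Its source is flat, so its ideal vanishes on each fiber. By Nakayama's lemma, the ideal is zero.
\end{proof}

\end{document}
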